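\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mdframed}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cc}{\mathsf{cc}}
\newcommand{\depth}{\mathsf{depth}}
\newcommand{\DRS}{\mathsf{DRS}}
\newcommand{\BRG}{\mathsf{BRG}}
\newcommand{\rev}{\mathsf{rev}}
\newcommand{\Lo}{\mathtt{L}}
\newcommand{\Hi}{\mathtt{H}}

\title{The Maximum Cumulative Pebbling Cost is\\ $\Theta(N^2\log\log N/\log N)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The cumulative pebbling cost $\cc(G)$ of a directed acyclic graph (DAG) $G$ is the least possible total, over all rounds, of the number of pebbles used by a parallel black pebbling of $G$. It governs the amortized cost of evaluating the Data-Independent Memory-Hard Function (iMHF) defined by $G$, so a designer wants a graph of constant indegree on which it is as large as possible. Alwen and Blocki proved that every such graph on $N$ nodes has $\cc(G)=O(N^2\log\log N/\log N)$, while the best constructions were known to reach $\Omega(N^2/\log N)$. We show that the upper bound is tight, and that the practical construction DRSample+BRG attains it. More generally, for every $\delta\ge2$ the maximum of $\cc(G)$ over DAGs with $N$ nodes and indegree at most $\delta$ is $\Theta(N^2\min\{1,\delta\log\log N/\log N\})$.

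On the way we determine the optimal trade-off for depth-robust graphs. With overwhelming probability, DRSample retains a path with $\Omega(N\cdot2^{-O(e\log N/N)})$ nodes after any $e\le N/16$ nodes are deleted. This matches Valiant's depth-reduction lemma for all such $e$, up to the constants. A block version of the bound proves a conjecture of Blocki, Harsha, Kang, Lee, Xing and Zhou.
\end{abstract}

\section{Introduction}
The parallel black pebbling game models a computation whose data dependencies are fixed in advance by a DAG $G$. A pebble on a node means that the value of that node is in memory. In one round the player may discard any pebbles, and may pebble any nodes whose parents were all pebbled in the previous round. The goal is to pebble the sinks. Alwen and Serbinenko~\cite{AS15} proposed charging one unit for each pebble in each round. The least total charge is the cumulative pebbling cost $\cc(G)$.

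Pebbling the $N$ nodes in topological order and never discarding shows that $\cc(G)\le N^2$. A complete DAG comes within a constant factor of this bound, but one step of a real computation reads only a few values. This paper answers the following question.
\begin{quote}
\emph{How large can $\cc(G)$ be when $G$ has $N$ nodes and small indegree?}
\end{quote}

\paragraph*{Optimal Memory-Hard Functions.}
An iMHF labels each node of $G$ with the hash of the labels of its parents. In the parallel random oracle model, $\cc(G)$ bounds from below the amortized memory cost of computing these labels~\cite{AS15}. The question above therefore asks how expensive a function of this kind can make a brute-force attack on passwords.

The known answers rest on depth-robustness. A DAG is $(e,d)$-depth robust if a path with $d$ nodes survives the deletion of any $e$ nodes. Valiant~\cite{Val77} showed that in a DAG of constant indegree, deleting $O(rN/\log N)$ nodes suffices to bring the depth down to $O(N/2^r)$. Alwen and Blocki~\cite{AB16} used this with $r=\Theta(\log\log N)$ to prove $\cc(G)=O(N^2\log\log N/\log N)$. In the other direction, Alwen, Blocki and Pietrzak~\cite{ABP17} proved that $(e,d)$-depth robust graphs have $\cc(G)\ge ed$, and obtained graphs with $\cc(G)=\Omega(N^2/\log N)$. The practical sampler DRSample~\cite{ABH17} achieves the same bound.

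Blocki et al.~\cite{BHKLXZ19} extended DRSample by a bit-reversal layer and called the result DRSample+BRG. They conjectured that DRSample is $(e,d,b)$-block depth robust with $e$ and $d$ of order $N\log\log N/\log N$ and $b$ of order $\log N/\log\log N$. They showed that DRSample+BRG would then meet the Alwen--Blocki bound. To our knowledge, no graph of constant indegree had been proved to have $\cc(G)=\omega(N^2/\log N)$.

\subsection{Our Contributions}
We close the gap, and we do so for every indegree.

\begin{theorem}\label{thm:main}
For all sufficiently large $N$ and all $\delta\ge2$, the maximum of $\cc(G)$ over DAGs with $N$ nodes and indegree at most $\delta$ is
\[
\Theta\left(N^2\cdot\min\left\{1,\frac{\delta\log\log N}{\log N}\right\}\right),
\]
with absolute implied constants. For $\delta=2$, DRSample+BRG attains this bound with probability $1-\exp(-\Omega(N/\log N))$.
\end{theorem}

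In particular, cumulative cost $\Omega(N^2)$ is possible exactly when $\delta=\Omega(\log N/\log\log N)$. The main step is a sharp analysis of DRSample. We write $\DRS_\Delta(N)$ for the version in which each node draws $\Delta$ random parents. Its indegree is at most $\Delta+1$, and $\Delta=1$ is the original sampler.

\begin{theorem}\label{thm:dr}
There are absolute constants $c,C>0$ with the following property. Let $N$ be a sufficiently large power of two and let $\Delta\ge1$. With probability $1-\exp(-\Omega(N/\log N))$, the graph $\DRS_\Delta(N)$ is
\[
\left(e,\ cN\cdot2^{-Ce\log N/(\Delta N)}\right)\text{-depth robust for every } e\le N/16 .
\]
\end{theorem}

By Valiant's lemma (Theorem~\ref{thm:valiant}), in any DAG of indegree $\delta$ one can delete $e$ nodes and leave depth at most $4N\cdot2^{-e\log N/(\delta N)}$. So Theorem~\ref{thm:dr} is optimal up to the values of $c$ and $C$. We also prove the conjecture of~\cite{BHKLXZ19}, with a larger depth than was conjectured (Corollary~\ref{cor:conj}).

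All of these results are asymptotic. Our constants are far too large to give concrete security bounds, and our graphs are random rather than explicit.

\subsection{Technical Ingredients}
Our proof resembles in outline the plan that Blocki, Lee and Zhou~\cite{BLZ20} used for a different purpose, namely to show that $\cc(G)$ is hard to approximate. They start from a dense graph whose robustness is proved by reasoning about colorings. They then discard most of its edges while keeping the coloring argument alive. Finally they add an overlay, due to~\cite{BHKLXZ19}, which turns $(e,d)$-depth robustness into cost $\Omega(N\min\{e,d\})$ in place of $ed$. Our three ingredients parallel these three steps, and the third follows their use of an overlay.

\subsubsection{Technical Ingredient 1: Colorings of a Dense Graph}
A DAG has depth at most $d$ exactly when it has a $d$-coloring that increases strictly along every edge. Our dense graph is the complete DAG on $n$ nodes, in which the edge $(u,v)$ has weight $1/(v-u)$. We prove that every $d$-coloring of half of its nodes fails to increase on edges of total weight $\Omega(n\log(n/4d))$. The proof attaches an event to each node of a color class. These events are disjoint, and the probability of each is controlled by the weight of the failed edges at its node. A large class therefore forces a large weight.

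\subsubsection{Technical Ingredient 2: Sparsification by Sampling}
The sparsification in~\cite{BLZ20} keeps the edges prescribed by an extremely depth-robust graph, which has logarithmic indegree. We can afford only indegree $O(\log n/\log\log n)$, where such graphs do not exist. Instead we sample each edge at a rate $\lambda$ times its weight, with $\lambda$ of order $1/\log\log n$.

\paragraph*{Challenges of a Union Bound.}
A fixed coloring is consistent with the sample with probability $\exp(-\Omega(\lambda n\log(n/4d)))$. In our range this is only $2^{-O(n)}$, and there are $2^{\Theta(n\log n)}$ colorings. We get around this by considering only the coloring of the sampled graph by depth. We compare the probability that it equals a given coloring with the same probability at half the sampling rate. The latter probabilities sum to at most one, and the comparison loses only a factor of two per node.

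\subsubsection{Technical Ingredient 3: Overlays}
The bound $\cc(G)\ge ed$ cannot give Theorem~\ref{thm:main}, since Valiant's lemma forces $ed=O(N^2/\log N)$ at constant indegree. An overlay rewards a different choice of parameters. Theorem~\ref{thm:dr} lets us gain a factor $\log\log N$ in $e$ while losing a factor $\sqrt{\log N}$ in $d$, and $\min\{e,d\}$ does not notice the loss. For indegree two, the superconcentrator overlay used in~\cite{BLZ20} would now finish the proof. We use the bit-reversal overlay because it is the one in the practical construction, and we extend its analysis to larger indegree.

\section{Related Work}
\paragraph*{Depth-Robust Graphs.}
Erd\H{o}s, Graham and Szemer\'edi~\cite{EGS75} built $(\Omega(N),\Omega(N))$-depth robust graphs of indegree $O(\log N)$, and Alwen et al.~\cite{ABP18} obtained the extremely depth-robust version. Indegree reduction gives $(\Omega(N/\log N),\Omega(N))$-depth robust graphs of indegree two~\cite{ABP17,ABH17}. At the other end of the range, Schnitger~\cite{Sch83} built $(\Omega(N),\Omega(N^{1-\varepsilon}))$-depth robust graphs of constant indegree for every fixed $\varepsilon>0$.

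The closest earlier result in between is due to Blocki and Cinkoske~\cite{BC21}. For $e=\Omega(N\log\log N/\log N)$ and constant indegree, they reach depth about $N/(\log N)^{1+\log\log N}$. For $e$ of the same order, Theorem~\ref{thm:dr} gives depth $\Omega(N/(\log N)^{\varepsilon})$ for any fixed $\varepsilon>0$.

\paragraph*{Sources of Our Tools.}
The coloring view of depth reduction appears in Valiant~\cite{Val77} and is central to Svensson~\cite{Sve12} and to~\cite{BLZ20}. The events in Lemma~\ref{lem:kraft} come from the analysis of random search trees by records~\cite{Ren62,SA96}. Lemma~\ref{lem:good} is a form of the ``good node'' argument of~\cite{EGS75}. Lemma~\ref{lem:sample} is a two-round exposure argument, similar in spirit to the sampling lemma of Karger, Klein and Tarjan~\cite{KKT95}. Contracting blocks to a metagraph follows~\cite{ABH17}. Lemma~\ref{lem:overlay} adapts the overlay analysis of~\cite{BHKLXZ19}, and its use of residue classes of rounds is from~\cite{ABP17}.

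\section{Preliminaries}
We write $[N]=\{0,\ldots,N-1\}$, and $\log$ is to base two. The depth of a DAG is the largest number of nodes on a directed path. The subgraph of $G$ induced by $U$ is $G[U]$. A DAG is \emph{$(e,d)$-depth robust} if, after any set of at most $e$ nodes is deleted, its depth is at least $d$. Otherwise it is \emph{$(e,d)$-reducible}. A DAG on $[N]$ is \emph{$(e,d,b)$-block depth robust} if its depth is at least $d$ after any $e$ intervals of $b$ consecutive nodes are deleted. We will work with aligned intervals.

\begin{definition}
Let $m$ divide $N$. The \emph{blocks} of size $m$ are the sets $\{im,\ldots,(i+1)m-1\}$ for $i\in[N/m]$. A DAG on $[N]$ is \emph{$d$-deep at scale $m$} if every union of at least half of these blocks induces a subgraph of depth at least $d$.
\end{definition}

\paragraph*{Graph Pebbling.}
A parallel pebbling of $G$ is a sequence of node sets $P_0=\emptyset,P_1,\ldots,P_\tau$ in which every sink appears, and in which all parents of every node of $P_t\setminus P_{t-1}$ belong to $P_{t-1}$. Its cost is $\sum_t|P_t|$, and $\cc(G)$ is the least cost of a parallel pebbling.

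\paragraph*{DRSample.}
The graph $\DRS_\Delta(N)$ has node set $[N]$ and contains every edge $(v-1,v)$. In addition, each node $v\ge2$ draws $\Delta$ parents, and all draws are independent. As in~\cite{ABH17}, a draw picks $i$ uniformly from $\{1,\ldots,\lfloor\log(v+1)\rfloor+1\}$ and sets $g=\min\{v,2^i\}$. It then picks a uniform integer $t$ with $\max\{g/2,2\}\le t\le g$ and returns $v-t$.

Fix a distance $t$ with $2\le t\le v$. The value $i=\lceil\log t\rceil$ is one of at most $2\log N$ choices. It gives a range that contains $t$ and has at most $2t$ elements. Hence
\begin{equation}\label{eq:harmonic}
\Pr[\text{a given draw of $v$ returns $u$}]\ \ge\ \frac1{4(v-u)\log N}\qquad(0\le u\le v-2).
\end{equation}
We use nothing about the draws beyond \eqref{eq:harmonic} and their independence.

\section{Optimal Depth-Robustness}
\subsection{Colorings of the Dense Graph}
Let $U$ be a finite set of integers and let $\chi:U\to\{1,2,\ldots\}$ be a coloring. Two elements $u<v$ of $U$ \emph{conflict} if $\chi(u)\ge\chi(v)$. The weight of $\chi$ is
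\[
W(\chi)=\sum_{\substack{u<v\\ u,v\text{ conflict}}}\frac1{v-u}.
\]
Let $\rho(u,v)$ be the distance between $u$ and $v$ in the sorted list of $U$, so that consecutive elements are at distance one. For $w\in U$ put
\[
\Phi(w)=\sum_{x\text{ conflicts with }w}\frac1{\rho(x,w)}.
\]
The following inequality is the core of the argument.

\begin{lemma}\label{lem:kraft}
For every color $i$ we have $\sum_{w:\chi(w)=i}\exp(-\Phi(w))\le1$.
\end{lemma}
\begin{proof}
We read $U$ in increasing order and write a word over $\{\Lo,\Hi\}$. An element of color less than $i$ contributes $\Lo$, and an element of color greater than $i$ contributes $\Hi$. An element $w$ of color $i$ contributes the two letters $\Lo\Hi$, and we place the \emph{marker} of $w$ between them. A letter is \emph{wrong} for $w$ if it is an $\Hi$ to the left of the marker of $w$, or an $\Lo$ to its right.

The wrong letters for $w$ correspond one-to-one to the elements $x$ that conflict with $w$. Count letters outward from the marker, separately on each side. The first letter on each side belongs to $w$ itself. So the wrong letter of $x$ has a position $j_x\ge\rho(x,w)+1$.

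Give the letters independent uniform priorities from $[0,1]$. A letter is a \emph{record} for $w$ if its priority exceeds that of every letter between it and the marker of $w$. Let $E_w$ be the event that no wrong letter for $w$ is a record for $w$. By Fact~\ref{fact:records}, the letter in position $j$ is a record with probability $1/j$, independently of the other letters on its side. The two sides use disjoint sets of priorities. Since $1-\frac1{t+1}\ge\exp(-1/t)$ for $t\ge1$,
\[
\Pr[E_w]=\prod_{x\text{ conflicts with }w}\Bigl(1-\frac1{j_x}\Bigr)\ \ge\ \exp(-\Phi(w)).
\]

It remains to check that these events are disjoint. Let $w<w'$ both have color $i$, and take the letter of highest priority between their markers. It is a record for both $w$ and $w'$. If it is an $\Lo$ then it is wrong for $w$, and if it is an $\Hi$ then it is wrong for $w'$. So $E_w$ and $E_{w'}$ cannot both occur.
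\end{proof}

The quantity $\Phi$ measures distances within $U$, whereas $W$ uses true distances. The two are comparable at many elements. Call $w\in U$ \emph{good} if $|x-w|\le8\rho(x,w)$ for all $x\in U\setminus\{w\}$. We prove the next lemma in Appendix~\ref{app:missing}.

\begin{lemma}\label{lem:good}
If $U\subseteq[n]$ and $|U|\ge n/2$, then at least $n/4$ elements of $U$ are good.
\end{lemma}

\begin{lemma}\label{lem:dense}
Let $U\subseteq[n]$ with $|U|\ge n/2$, and let $0<d\le n/4$. Every coloring $\chi$ of $U$ with at most $d$ colors satisfies
\[
W(\chi)\ge\frac n{64}\ln\frac n{4d}.
\]
\end{lemma}
\begin{proof}
Let $k_i$ be the number of good elements of color $i$, and let $k=\sum_ik_i\ge n/4$. By Lemma~\ref{lem:kraft} and convexity of the exponential, if $k_i>0$ then the average of $\Phi$ over these $k_i$ elements is at least $\ln k_i$. Each conflicting pair has two endpoints, so
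\[
W(\chi)\ \ge\ \frac12\sum_{w\text{ good}}\ \sum_{x\text{ conflicts with }w}\frac1{|x-w|}
\ \ge\ \frac1{16}\sum_{w\text{ good}}\Phi(w)
\ \ge\ \frac1{16}\sum_ik_i\ln k_i .
\]
At most $d$ of the $k_i$ are nonzero. Convexity of $x\ln x$ gives $\sum_ik_i\ln k_i\ge k\ln(k/d)$, which is at least $\frac n4\ln\frac n{4d}$.
\end{proof}

\subsection{Sparsifying the Dense Graph}
We now replace the weighted complete DAG by a random sample of its edges.

\begin{mdframed}
\begin{center}Random Graph $H(n,D,\theta)$\end{center}
\noindent\underline{Input}: Integers $n,D\ge1$, and $\theta>0$ with $\sum_{t=1}^{n-1}\theta/t\le1$.
\begin{enumerate}
\item Each node $v\in[n]$ makes $D$ draws. All draws are independent.
\item A draw of $v$ returns each $u<v$ with probability $\theta/(v-u)$. With the remaining probability it returns nothing.
\end{enumerate}
\noindent\underline{Output}: The DAG on $[n]$ with an edge $(u,v)$ whenever some draw of $v$ returns $u$.
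\end{mdframed}

\begin{lemma}\label{lem:sample}
Fix $U\subseteq[n]$. Suppose that every coloring of $U$ with at most $d$ colors has weight at least $W_0$. Then $H=H(n,2D,\theta)$ satisfies
\[
\Pr[\depth(H[U])\le d]\ \le\ 2^{|U|}\exp(-D\theta W_0).
\]
\end{lemma}
\begin{proof}
For $v\in U$, let $\chi_H(v)$ be the largest number of nodes on a path of $H[U]$ that ends at $v$. Define $\chi_{H'}$ in the same way for $H'=H(n,D,\theta)$. Fix a coloring $\chi:U\to\{1,\ldots,\lfloor d\rfloor\}$, and for $v\in U$ put
\[
A_v=\{u\in U:u<v,\ \chi(u)=\chi(v)-1\},\qquad
B_v=\{u\in U:u<v,\ \chi(u)\ge\chi(v)\}.
\]
Say that a list of draws of $v$ \emph{fits} if both of the following hold:
\begin{itemize}
\item none of the draws lies in $B_v$;
\item either $\chi(v)=1$, or at least one of the draws lies in $A_v$.
\end{itemize}
By induction on $v$, we have $\chi_H=\chi$ if and only if the draws of every $v\in U$ fit. The same holds for $H'$. Let $f_v(j)$ be the probability that a list of $j$ draws of $v$ fits. Then
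\[
\Pr[\chi_H=\chi]=\prod_{v\in U}f_v(2D),\qquad
\Pr[\chi_{H'}=\chi]=\prod_{v\in U}f_v(D).
\]

Let $q_v=\theta\sum_{u\in B_v}1/(v-u)$ be the probability that a single draw of $v$ lies in $B_v$. Note that $\sum_vq_v=\theta W(\chi)\ge\theta W_0$. Split the $2D$ draws of $v$ into two halves. If the whole list fits, then one of the halves fits and the other avoids $B_v$. Therefore
\[
f_v(2D)\le2f_v(D)(1-q_v)^D\le2f_v(D)\exp(-Dq_v).
\]
Multiplying over $v\in U$ gives
\[
\Pr[\chi_H=\chi]\ \le\ 2^{|U|}\exp(-D\theta W_0)\cdot\Pr[\chi_{H'}=\chi].
\]
Now sum over $\chi$. The left side sums to $\Pr[\depth(H[U])\le d]$, and the probabilities $\Pr[\chi_{H'}=\chi]$ sum to at most one.
\end{proof}

\begin{theorem}\label{thm:template}
Let $H=H(n,2D,\theta)$ and $\lambda=D\theta$. With probability at least $1-\exp(-n)$, every $U\subseteq[n]$ with $|U|\ge n/2$ satisfies
\[
\depth(H[U])>\frac n4\exp(-192/\lambda).
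\]
\end{theorem}
\begin{proof}
Let $d=\frac n4\exp(-192/\lambda)$. By Lemma~\ref{lem:dense} we may apply Lemma~\ref{lem:sample} with $W_0=3n/\lambda$. So a fixed $U$ fails with probability at most $2^n\exp(-3n)$. There are at most $2^n$ sets $U$, and $4^n\exp(-3n)\le\exp(-n)$.
\end{proof}

\paragraph*{From the Sampled Graph to DRSample.}
At every scale, the blocks of DRSample contain a copy of the random graph $H$. Put $C_0=192\cdot128$.

\begin{theorem}\label{thm:blocks}
Let $m$ and $N$ be powers of two with $8\le m\le N/2$, and let $\Delta\ge1$. With probability at least $1-\exp(-N/m)$, the graph $\DRS_\Delta(N)$ is $d$-deep at scale $m$ for
\[
d=\frac N{16}\exp\left(-\frac{C_0\log N}{m\Delta}\right).
\]
\end{theorem}
\begin{proof}
Let $n=N/m$, $s=m/4$ and $\theta=1/(16\log N)$. Split each block into four quarters of $s$ consecutive nodes. Call the first quarter its \emph{entrance} and the third quarter its \emph{exit}.

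Let $i<j$. If $u$ is in the exit of block $i$ and $v$ is in the entrance of block $j$, then $2\le v-u\le(j-i)m$. By \eqref{eq:harmonic}, a draw of $v$ lands in the exit of block $i$ with probability at least
\[
\frac s{4(j-i)m\log N}=\frac\theta{j-i}.
\]
Using independent coins, we \emph{accept} such a draw with whatever probability makes the chance of an accepted draw in this exit exactly $\theta/(j-i)$. We accept no other draws. Form a graph on $[n]$ that has the edge $(i,j)$ whenever an accepted draw from the entrance of block $j$ lands in the exit of block $i$. Each entrance, apart from that of block $0$, makes $s\Delta$ draws, and $s$ is even. So this graph is distributed as $H(n,2D,\theta)$ with $D=m\Delta/8$. Thus $\lambda=D\theta=m\Delta/(128\log N)$.

A path through $t$ nodes of this graph lifts to a path of $\DRS_\Delta(N)$ that stays inside the corresponding blocks. Within each block the lifted path follows the edges $(v-1,v)$ from the entrance to the exit, so it covers the second quarter. It therefore has at least $st$ nodes. The claim follows from Theorem~\ref{thm:template}, because $sn/4=N/16$ and $192/\lambda=C_0\log N/(m\Delta)$.
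\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dr}]
Let $L=\log N$. With probability at least $1-L\exp(-N/L)$, the conclusion of Theorem~\ref{thm:blocks} holds for all powers of two $m$ with $8\le m\le L$. Assume that it does. Given $0<e\le N/16$, let $m$ be the largest power of two that is at most $\min\{N/(2e),L\}$. Then $m\ge8$, and deleting $e$ nodes leaves at least half of the blocks intact. Moreover $1/m\le4e/N+2/L$. So the remaining depth is at least
\[
\frac N{16}\exp(-2C_0)\exp\left(-\frac{4C_0\,eL}{\Delta N}\right).
\]
For $e=0$ the path through all $N$ nodes suffices.
\end{proof}

\begin{corollary}\label{cor:conj}
With probability $1-\exp(-\Omega(N/\log N))$, the graph $\DRS_1(N)$ is $(e,d,b)$-block depth robust with
\[
e=\Theta\left(\frac{N\log\log N}{\log N}\right),\qquad
d=\frac N{16\sqrt{\log N}},\qquad
b=\Theta\left(\frac{\log N}{\log\log N}\right).
\]
\end{corollary}
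\begin{proof}
Apply Theorem~\ref{thm:blocks} with the least power of two $m\ge2C_0\log N/\ln\log N$. Take $b=m$ and $e=N/(4m)$. An interval of $m$ nodes meets at most two blocks, so $e$ such intervals meet at most half of the blocks.
\end{proof}

\section{Putting the Pieces Together}
We now turn depth-robustness into pebbling cost. For $N$ a power of two and $x\in[N]$, let $\rev(x)$ be the number whose $(\log N)$-bit expansion is the reverse of that of $x$.

\begin{definition}[Bit-Reversal Overlay]
Let $G$ be a DAG on $[N]$ that contains all edges $(v-1,v)$. The graph $\BRG_\Delta(G)$ consists of $G$ and new nodes $y_0,\ldots,y_{N-1}$, with the following additional edges:
\begin{itemize}
\item the path $(N-1)\to y_0\to y_1\to\cdots\to y_{N-1}$;
\item an edge from $\rev((j\Delta+i)\bmod N)$ to $y_j$, for every $j\in[N]$ and $i\in[\Delta]$.
\end{itemize}
\end{definition}

The graph $\BRG_\Delta(\DRS_\Delta(N))$ has $2N$ nodes and indegree at most $\Delta+1$. For $\Delta=1$ it is DRSample+BRG~\cite{BHKLXZ19}. We prove the following lemma at the end of this section.

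\begin{lemma}\label{lem:overlay}
Let $N$, $m$ and $\Delta$ be powers of two with $m\ge2$ and $N/m\ge\max\{8,\Delta\}$. Let $G$ be a DAG on $[N]$ that contains all edges $(v-1,v)$ and is $d$-deep at scale $m$. Then
\[
\cc(\BRG_\Delta(G))\ \ge\ \frac N{16}\min\left\{\frac Nm,\ \Delta d\right\}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Lower bound.} First let $N$ be a large power of two, let $L=\log N$, and let $\Delta\le L$ be a power of two. Put $\mu=\min\{1,\Delta\ln L/L\}$. Let $m$ be the least power of two such that
\[
m\ge8\qquad\text{and}\qquad m\ge\frac{2C_0L}{\Delta\ln L}.
\]
Then $m=O(L)$ and $N/m\ge\mu N/(4C_0)$. By Theorem~\ref{thm:blocks}, with probability $1-\exp(-\Omega(N/L))$ the graph $G=\DRS_\Delta(N)$ is $d$-deep at scale $m$ for $d=N/(16\sqrt L)$. Since $\ln L\le\sqrt L$, we have $\Delta d\ge\mu N/16$. Lemma~\ref{lem:overlay} now gives
\[
\cc(\BRG_\Delta(G))\ \ge\ \frac{\mu N^2}{64C_0}.
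\]
Taking $\Delta=1$ proves the claim about DRSample+BRG.

For general $\delta$, let $\Delta$ be the largest power of two that is at most $\min\{\delta-1,L\}$. Then $\mu=\Omega(\min\{1,\delta\log L/L\})$. For a general number of nodes, use the largest graph of this form that fits and add isolated nodes. This affects the bound only by a constant factor.

\emph{Upper bound.} This is the argument of~\cite{AB16}. Let $G$ have $N$ nodes and indegree at most $\delta$, and let $L=\lceil\log N\rceil$. Theorem~\ref{thm:valiant} with $r=\lceil2\log L\rceil$ shows that $G$ is $(e,d)$-reducible for some $e=O(\delta N\log L/L)$ and $d=O(N/L^2)$. Theorem~\ref{thm:ab} with $g=\lceil N/L\rceil$ then gives $\cc(G)=O(\delta N^2\log L/L)$. We also have $\cc(G)\le N^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:overlay}]
Depths are integers, so we may round $d$ up and assume it is a positive integer. Let $n=N/m$ and $g=n/\Delta$. Divide $y_0,\ldots,y_{N-1}$ into consecutive \emph{windows} of $g$ nodes.

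The parents in $G$ of a window include the nodes $\rev(x)$, where $x$ runs over $n$ consecutive residues modulo $N$. The lowest $\log n$ bits of $x$ take every value, and hence so do the highest $\log n$ bits of $\rev(x)$. So every window has a parent in every block.

Fix a pebbling, and let $t_j$ be the first round in which $y_j$ is pebbled. Then $t_0<t_1<\cdots<t_{N-1}$. Group the windows into $N/(2g)$ consecutive pairs. To the pair that starts at $y_j$ we assign the rounds from $t_j$ to $T=t_{j+2g-1}$. Different pairs receive disjoint sets of rounds. We show that the total cost $K$ of the rounds assigned to a pair satisfies
\begin{equation}\label{eq:pair}
K\ge\frac n8\min\{g,d\}.
\end{equation}
Summing \eqref{eq:pair} over all pairs gives $\frac N{16}\min\{n,\Delta d\}$, as required.

If $|P_t|\ge n/8$ in every round from $t_j$ to $t_{j+g-1}$, then $K\ge gn/8$ and \eqref{eq:pair} holds. Otherwise, fix a round $t^*$ in this range with $|P_{t^*}|\le n/8-1$.

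\begin{itemize}
\item \textsf{Step 1: Most blocks are pebbled again.}
Call block $i$ \emph{fresh} if $i<n-1$ and neither block $i$ nor block $i+1$ meets $P_{t^*}$. At most $2(n/8-1)+1<n/4$ blocks are not fresh. Let block $i$ be fresh. The nodes of the second window are first pebbled in $(t^*,T]$, so one of their parents, a node $x$ of block $i+1$, carries a pebble in some round of $[t^*,T]$. Every node $z$ of block $i$ is joined to $x$ by the path $z,z+1,\ldots,x$, which has no pebble in round $t^*$. Following this path backward from $x$ shows that $z$ carries a pebble in some round of $(t^*,T]$.

\item \textsf{Step 2: A cheap pebbling leaves a long path untouched.}
Suppose that $K\le dn/4$. For $a\in[d]$, let $S_a$ be the union of the sets $P_t$ with $t\in(t^*,T]$ and $t\equiv a\pmod d$. Since $\sum_a|S_a|\le K$, we can fix $a$ with $|S_a|\le n/4$. At least $n/2$ blocks are fresh and disjoint from $S_a$. As $G$ is $d$-deep at scale $m$, their union contains a path $v_1,\ldots,v_d$.

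\item \textsf{Step 3: The path holds pebbles for $d$ consecutive rounds.}
By Step 1, $v_d$ carries a pebble in some round $t\in(t^*,T]$. The path has no pebble in round $t^*$. Let $t'\ge t^*$ be the last round before $t$ in which it has no pebble. After round $t'$, the node $v_i$ cannot be pebbled before round $t'+i$. Hence $t-t'\ge d$, and one of the rounds in $(t',t]$ is congruent to $a$ modulo $d$. The path has a pebble in that round, so it meets $S_a$. This contradicts Step 2.
\end{itemize}
Therefore $K>dn/4$, and \eqref{eq:pair} holds in this case too.
\end{proof}

\appendix
\section{Useful Theorems}
The two theorems below are needed only for the upper bounds. The lower bounds use only Fact~\ref{fact:records}.

\begin{theorem}[\cite{Val77}]\label{thm:valiant}
Let $G$ be a DAG with $N$ nodes and indegree at most $\delta$. Let $L=\lceil\log N\rceil$, and let $r$ be an integer with $0\le r\le L$. There is a set of at most $r\delta N/L$ nodes whose deletion leaves depth at most $2^{L-r}$.
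\end{theorem}

\begin{theorem}[\cite{AB16}]\label{thm:ab}
An $(e,d)$-reducible DAG $G$ with $N$ nodes and indegree at most $\delta$ satisfies $\cc(G)\le eN+\delta gN+N^2d/g$ for every $g\ge d$.
\end{theorem}

\begin{fact}[\cite{Ren62}]\label{fact:records}
Let $X_1,\ldots,X_k$ be independent and uniform on $[0,1]$. The events ``$X_j>X_i$ for all $i<j$'', for $j=1,\ldots,k$, are mutually independent, and the $j$-th of them has probability $1/j$.
\end{fact}

\section{Missing Proofs}\label{app:missing}
\noindent\textbf{Reminder of Lemma~\ref{lem:good}.}
\emph{If $U\subseteq[n]$ and $|U|\ge n/2$, then at least $n/4$ elements of $U$ are good.}

\begin{proof}
Write $U=\{u_1<\cdots<u_k\}$. Call an index $a$ \emph{right-bad} if some $b>a$ satisfies $u_b-u_a>8(b-a)$, and call such a $b$ a witness for $a$. Let $a_1$ be the least right-bad index and $b_1$ a witness for it. Given $b_t$, let $a_{t+1}$ be the least right-bad index that is at least $b_t$, and let $b_{t+1}$ be a witness for it. Stop when no such index exists.

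Every right-bad index lies in one of the ranges $[a_t,b_t)$, and the intervals $[u_{a_t},u_{b_t})$ are disjoint subsets of $[n]$. So the number of right-bad indices is at most
\[
\sum_t(b_t-a_t)\ \le\ \frac18\sum_t(u_{b_t}-u_{a_t})\ \le\ \frac n8 .
\]
By symmetry, at most $n/8$ indices $a$ have some $b<a$ with $u_a-u_b>8(a-b)$. Every other element of $U$ is good, and there are at least $n/2-2\cdot n/8=n/4$ of them.
\end{proof}

\end{document}
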